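\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),ref=(\roman*)}

\newcommand{\bS}{\mathbb S}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\Mot}{\mathrm{Mot}}\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\CycSp}{\mathrm{CycSp}}
\newcommand{\Cyc}{\mathrm{Cyc}}\newcommand{\TCart}{\mathrm{TCart}}
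\newcommand{\add}{\mathrm{add}}\newcommand{\triv}{\mathrm{triv}}
\newcommand{\xto}{\xrightarrow}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Fiber}{Fiber}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\sh}{sh}

\title{Localizing motives and cyclotomic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the category of localizing motives at every chromatic height $n\geq 2$. Topological Hochschild homology induces a symmetric monoidal equivalence between its $T(n)$-localization and the $T(n)$-localization of the right completion of the category of cyclotomic spectra. Equivalently, finitary localizing invariants with $T(n)$-local values are the same thing as colimit-preserving functors on connective cyclotomic spectra. At height one and for odd $p$, we identify the motives of $p$-power torsion categories with $K(1)$-local spectra with a circle action.

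We also answer a question of Efimov on the K\"unneth formula for categories of localizing motives. The formula holds over commutative ring spectra at heights $\geq 2$, and it is false in general.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Blumberg, Gepner and Tabuada \cite{BGT13} constructed the universal finitary localizing invariant
\[
\cU:\Catp\to\Mot
\]
of small idempotent-complete stable categories. Its target is the category of localizing motives, whose unit object corepresents non-connective $K$-theory. This category is defined by generators and relations, and the definition says little about its objects and morphisms. Its formal properties are now better understood. Every motive is the motive of a category \cite{RSW25}, the category $\Mot$ is rigid by a theorem of Efimov \cite{E25}, and it is not compactly generated \cite{Ram26}. One would like to go further and identify $\Mot$ with a category whose description does not involve stable categories at all.

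There is a natural candidate. Following Kaledin \cite{Kal10}, one views topological Hochschild homology as a realization functor from motives to cyclotomic spectra, see also \cite{BM15,BG16}. Efimov \cite{E25} proved that this functor induces an isomorphism on morphisms from the reduced motive of $\bS[t]$ to the motive of a connective ring spectrum. The realization is far from being an equivalence: for instance, modulo $p$ it kills all $\Q$-linear categories. We show that at heights $\geq 2$ it becomes an equivalence, once the target is chosen correctly.

Fix a prime $p$. Let $\CycSp_{\geq 0}$ be the category of connective $p$-typical cyclotomic spectra, and let
\[
\Cyc=\CycSp_{\geq 0}\otimes\Sp
\]
be its stabilization. This is the right completion of $\CycSp$ for the $t$-structure of Antieau and Nikolaus \cite{AN21}. For a presentable stable category $\cC$, we write $\cC_{T(n)}$ for its Bousfield localization at the telescope $T(n)$. The following is a special case of Theorem \ref{th:main}.

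\begin{theo}\label{th:main_intro}
For every $n\geq 2$ there is an equivalence of symmetric monoidal categories
\[
\Mot_{T(n)}\xto{\sim}\Cyc_{T(n)},
\]
which sends the motive of a ring spectrum $A$ to $\THH(\tau_{\geq 0}A)$.
\end{theo}

The right completion cannot be omitted. For $p\geq 5$ the Adams summand $\ell$ has nonzero $T(2)$-local $K$-theory \cite{AR02}. On the other hand, $\THH(\ell)$ is $T(2)$-acyclic as an object of $\CycSp$, because its underlying spectrum is so. It is not $T(2)$-acyclic in $\Cyc$.

The theorem classifies localizing invariants, and in this form it can be stated without mentioning $\Mot$ or $\Cyc$; see Corollary \ref{cor:invariants}.

\begin{cor}
Let $n\geq 2$. The category of finitary localizing invariants $\Catp\to\Sp_{T(n)}$ is equivalent to the category of colimit-preserving functors $\CycSp_{\geq 0}\to\Sp_{T(n)}$. A morphism between such invariants is an isomorphism as soon as it is an isomorphism on the single ring $\bS[t]$.
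\end{cor}

The second assertion says that $\Mot_{T(n)}$ is generated under colimits and shifts by the affine line. In contrast, $\Mot$ itself is not generated even by the motives of all connective ring spectra \cite{E25}. In the other direction, we obtain a new fact about cyclotomic spectra: the pairing $L_{T(n)}\TC(X\otimes Y)$ on $\Cyc_{T(n)}$ is perfect.

The closest earlier result is due to Land, Mathew, Meier and Tamme \cite{LMMT24}. Using their purity theorem, which relies in part on \cite{CMNN24}, they proved that $L_{T(n)}K(A)\cong L_{T(n)}\TC(\tau_{\geq 0}A)$ for $n\geq 2$. This is the assertion of Theorem \ref{th:main_intro} about morphisms out of the unit object, and it is an input for us. Our main task is to construct the functor, that is, to show that $\THH$ of the connective cover is a symmetric monoidal localizing invariant with values in $\Cyc_{T(n)}$. For this we prove a purity theorem in the category $\Cyc$ (Theorem \ref{th:cyc_purity}). It combines the topological Cartier modules of \cite{AN21} with a relative form of an argument of Keenan and McCandless \cite{KM24}. Efimov's rigidity theorem then lets us pass from morphisms out of the unit to all morphisms.

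Theorem \ref{th:main_intro} is false for $n=1$, because of the motive of $\Q$. For odd $p$ we show that categories on which $p$ is invertible are the only part that $\THH$ does not see. The proof uses the description of $\THH(\Z)$ due to Devalapurkar and Raksit \cite{DR25}.

\begin{theo}\label{th:one_intro}
Let $p$ be odd. Then $\THH$ identifies the kernel of the quotient functor from $\Mot_{T(1)}$ to $(\Mot_{\bS[1/p]})_{T(1)}$ with the category $\Fun(BS^1,\Sp_{T(1)})$.
\end{theo}

Here $\Mot_R$ denotes the category of motives of $R$-linear categories. We obtain no description of $(\Mot_{\bS[1/p]})_{T(1)}$, which contains the \'etale $K$-theory of dg categories in characteristic zero, nor of rational motives.

Our last result concerns motives over a base. For rigid symmetric monoidal categories $\cE_1\leftarrow\cE_0\to\cE_2$, Efimov \cite{E25} proved that the functor
\begin{equation}\label{eq:Kunneth}
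\Mot_{\cE_1}\otimes_{\Mot_{\cE_0}}\Mot_{\cE_2}\to\Mot_{\cE_1\otimes_{\cE_0}\cE_2}
\end{equation}
is fully faithful, and asked whether it is an equivalence.

\begin{theo}\label{th:base_intro}
\begin{enumerate}
\item For $n\geq 2$ and any $\bE_\infty$-ring $R$, we have
\[
(\Mot_R)_{T(n)}\simeq\Mod_{\THH(\tau_{\geq 0}R)}(\Cyc_{T(n)}).
\]
If each $\cE_i$ is the category of modules over an $\bE_\infty$-ring, then \eqref{eq:Kunneth} becomes an equivalence after $T(n)$-localization.
\item The functor \eqref{eq:Kunneth} is not an equivalence when $\cE_0=\Sp$ and $\cE_1=\cE_2$ is the category of $\Z/2$-graded spectra.
\end{enumerate}
\end{theo}

The paper is organized as follows. Section \ref{sec:prelim} fixes the notation and states the results that we use. In Section \ref{sec:cyc} we study the category $\Cyc$ and prove the purity theorem. Theorem \ref{th:main_intro} is proved in Section \ref{sec:main}, Theorem \ref{th:base_intro} in Section \ref{sec:base}, and Theorem \ref{th:one_intro} in Section \ref{sec:one}.

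\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}

By a category we mean an $\infty$-category, and by a ring we mean an $\bE_1$-ring spectrum. The symbol $\Hom$ denotes mapping spectra, and $K$ denotes non-connective $K$-theory. We put $\cU(A)=\cU(\Perf A)$. A set of objects \emph{generates} a presentable stable category if it does so under colimits and shifts. It generates a small stable category if it does so as a thick subcategory.

We use the universal property of $\Mot$ in its plain form \cite{BGT13} and in its symmetric monoidal form \cite{BGT14}.

For $n\geq 1$ we choose the telescope $T(n)$ at the prime $p$ to be a ring spectrum. We put $T(0)=\bS[1/p]$. For $n\geq 1$, a bounded above spectrum is $T(n)$-acyclic, and so is any module over a $T(n)$-acyclic ring. Throughout the paper
\[
E=\bigoplus_{n\in S}T(n),
\]
where $S$ is a non-empty set of positive integers. We say that $E$ \emph{has heights $\geq 2$} if $1\notin S$. Since $E[1/p]=0$, a spectrum $X$ is $E$-acyclic if and only if $X/p$ is.

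\subsection{Bousfield localization}

An object $X$ of a presentable stable category $\cC$ is \emph{$E$-acyclic} if $X\otimes E=0$. We write $\cC_E$ for the quotient of $\cC$ by the $E$-acyclic objects. If $\cC$ is presentably symmetric monoidal, then so is $\cC_E$.

We call $\cC$ \emph{$E$-local} if it has no nonzero $E$-acyclic objects. The category $\cC_E$ is $E$-local, because $E$ is a retract of $E\otimes E$. Colimit-preserving functors preserve $E$-acyclic objects. Hence such a functor from $\cC$ to an $E$-local category factors uniquely through $\cC_E$. For the same reason, an adjunction in which both functors preserve colimits descends to the localizations.

\begin{lemma}\label{lem:unit}
Let $\cC$ be a presentably symmetric monoidal stable category such that $\Hom_\cC(1,-)/p$ preserves colimits. Then
\[
\Hom_{\cC_E}(1,X)\cong L_E\Hom_\cC(1,X)\quad\text{for }X\in\cC,
\]
and the functor $\Hom_{\cC_E}(1,-):\cC_E\to\Sp_E$ preserves colimits.
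\end{lemma}

\begin{proof}
Put $\Gamma=\Hom_\cC(1,-)$. We have $(\Gamma(X)/p)\otimes E\cong\Gamma(X\otimes E)/p$, so $\Gamma$ preserves $E$-equivalences. Let $X\to X'$ be the $E$-localization of $X$ in $\cC$. The spectrum $\Gamma(X')$ is $E$-local, since $1\otimes A$ is $E$-acyclic for every $E$-acyclic spectrum $A$. Thus $\Gamma(X')\cong L_E\Gamma(X)$. The last assertion can be checked modulo $p$.
\end{proof}

In particular, $\Hom_{\Mot_E}(1,\cU(\cC))\cong L_EK(\cC)$.

\subsection{Rigidity}

For an object $N$ of a presentably symmetric monoidal category, we put $N^\vee=\underline{\Hom}(N,1)$. A morphism $N\to N'$ is \emph{trace-class} if it is induced by a morphism $1\to N^\vee\otimes N'$, called a witness.

\begin{theo}[\cite{E25}]\label{th:rigidity}
If $\cE$ is a rigid presentable stable symmetric monoidal category, then so is the category $\Mot_\cE$ of localizing motives over $\cE$.
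\end{theo}

For an $\bE_\infty$-ring $R$ we put $\Mot_R=\Mot_{\Mod_R}$, and we write $K(M)=\Hom(1,M)$ for $M\in\Mot_R$. We use the following consequences of rigidity, see loc.~cit.
\begin{itemize}
\item[(R1)] In $\Mot$, a morphism is compact if and only if it is trace-class. The colimits of sequences of trace-class morphisms generate $\Mot$.
\item[(R2)] The category $\Mot_R$ is self-dual, with evaluation $K(M\otimes N)$. It is generated by the motives of $R$-algebras. Hence $M\in\Mot_R$ is $E$-acyclic if and only if $K(M\otimes\cU(B))$ is $E$-acyclic for all $R$-algebras $B$.
\end{itemize}

The next lemma is standard.

\begin{lemma}\label{lem:trace_class}
Let $N=\varinjlim_i N_i$ be the colimit of a sequence of trace-class morphisms in $\Mot$. Let $G:\Mot\to\cD$ be a colimit-preserving symmetric monoidal functor to a presentable stable category. For $Y\in\cD$, the evaluation maps induce an isomorphism
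\[
\varprojlim_i\Hom_\cD(1,G(N_i^\vee)\otimes Y)\xto{\sim}\Hom_\cD(G(N),Y).
\]
It is compatible with colimit-preserving symmetric monoidal functors out of $\cD$.
\end{lemma}

\begin{proof}
Evaluation gives a map of towers from $\Hom(1,G(N_i^\vee)\otimes Y)$ to $\Hom(G(N_i),Y)$, natural in $\cD$. A witness $1\to N_i^\vee\otimes N_{i+1}$ gives a map
\[
\Hom(G(N_{i+1}),Y)\to\Hom(1,G(N_i^\vee)\otimes Y).
\]
Its compositions with the evaluation maps are homotopic to the transition maps of the two towers. Hence the limits agree.
\end{proof}

\subsection{Cyclotomic spectra}\label{ssec:cyclotomic}

As in \cite{AN21}, an object of $\CycSp$ is a spectrum $X$ with an $S^1$-action and an equivariant map $\varphi:X\to X^{tC_p}$. We put $\TC(X)=\Hom(\bS^{\triv},X)$. Modulo $p$, mapping spectra in $\CycSp$ agree with those in the category of integral cyclotomic spectra of \cite{NS18}, because $(X/p)^{tC_l}=0$ for primes $l\neq p$. The functor $\THH:\Catp\to\CycSp$ is a symmetric monoidal finitary localizing invariant.

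The reduced $\THH$ of the monoid ring $\bS[t]$ is
\[
P=\bigoplus_{w\geq 1}\Sigma^\infty_+(S^1/C_w),
\]
with Frobenius taking the summand $w$ to the summand $pw$. The summands with $w=p^j$, $j\geq 0$, form a direct summand $P_1$ of $P$ in $\CycSp$. The formula for mapping spectra in a lax equalizer gives
\[
\Hom(P_1,X)=\Fiber\Big(\prod_{j\geq 0}X^{hC_{p^j}}\to\prod_{j\geq 0}(X^{tC_p})^{hC_{p^j}}\Big)=\TR(X),
\]
the $p$-typical topological restriction homology; compare \cite{BM15,McC24}. We need the following results.
\begin{itemize}
\item[(C1)] \cite[Theorem 2.1]{AN21} The objects with connective underlying spectrum form the connective part of an accessible $t$-structure on $\CycSp$, compatible with the tensor product.
\item[(C2)] \cite[Theorem 9 and Section 3]{AN21} There is a presentable stable category $\TCart$ of topological Cartier modules, with a $t$-structure and a conservative $t$-exact forgetful functor to $\Sp$ which preserves colimits. On bounded below objects, $\TR$ lifts to a fully faithful $t$-exact functor to $\TCart$, with left adjoint $M\mapsto M/V$.
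\item[(C3)] \cite[Section 2]{CMM21} The functor $\TC/p:\CycSp_{\geq 0}\to\Sp$ preserves colimits.
\item[(C4)] \cite{McC24} For a connective ring $R$, the integral version of $\TR(R)$ is corepresented by $P$ and is naturally isomorphic to
\[
\Omega\varprojlim_iK(R[t]/t^i,(t)).
\]
In particular, $\TR(R)/p$ is a natural retract of the reduction of this spectrum modulo $p$.
\end{itemize}

\subsection{Connective covers of stable categories}\label{ssec:covers}

We use the following \emph{reduction to rings} repeatedly. Let $F:\cC\to\cD$ be a functor in $\Catp$. Suppose that a set of objects generates $\cC$ and that its image generates $\cD$. Then $F$ is a filtered colimit of the functors
\[
\Perf(\End(x))\to\Perf(\End(Fx)),
\]
where $x$ runs through the direct sums of finite subsets of the given set.

For a small additive category $\cA$, let $\Perf(\cA)$ be the category of compact objects among additive functors $\cA^{op}\to\Sp$. It is generated by the representable functors $h_x$, which take connective values. By reduction to rings, $\THH(\cA):=\THH(\Perf\cA)$ is connective. The functor $\Perf(-)$ is symmetric monoidal, and it is left adjoint to the forgetful functor $\cC\mapsto\cC^{\add}$ from $\Catp$ to additive categories. We put
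\[
\cC^\flat=\Perf(\cC^{\add}),\qquad\text{so that}\quad
\Hom_{\cC^\flat}(h_x,h_y)=\tau_{\geq 0}\Hom_\cC(x,y).
\]
The functor $(-)^\flat$ is lax symmetric monoidal and commutes with filtered colimits. There is a natural counit $\cC^\flat\to\cC$.

Let $\cA\subset\cB$ be a full additive subcategory. Then $\Perf\cA\to\Perf\cB$ is fully faithful; let $\cQ$ be its cofiber in $\Catp$. For $y\in\cB$, let $h_y'\to h_y$ be the colocalization of $h_y$ onto $\Ind(\Perf\cA)$. The restriction of $h_y$ to $\cA$ is connective, so $h'_y$ is a colimit of objects $h_a$ with $a\in\cA$. Therefore
\begin{equation}\label{eq:quotient}
\Hom_\cQ(h_x,h_y)=\Cone(h'_y(x)\to h_y(x))
\end{equation}
is connective for $x,y\in\cB$. We obtain a cofiber sequence in $\CycSp_{\geq 0}$:
\begin{equation}\label{eq:cofiber}
\THH(\cA)\to\THH(\cB)\to\THH(\cQ).
\end{equation}

We use three theorems on $K$-theory.
\begin{itemize}
\item[(K1)] \emph{Purity} \cite{LMMT24,CMNN24}. For $n\geq 1$, a map of rings which is a $T(n-1)\oplus T(n)$-equivalence induces a $T(n)$-equivalence on $K$-theory.
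\item[(K2)] \cite{DGM13} For a connective ring $R$, the fiber of the cyclotomic trace $K(R)/p\to\TC(R)/p$ maps isomorphically to the corresponding fiber for $\pi_0R$.
\item[(K3)] \cite{Cor23}, see also \cite{KM24}. Let $(R_i)_{i\geq 1}$ be connective rings, and let $\Proj R_i$ be the additive category of finitely generated projective $R_i$-modules. Then the map
\[
K\Big(\Perf\Big(\prod_i\Proj R_i\Big)\Big)\to\prod_iK(R_i)
\]
is an isomorphism on connective covers.
\end{itemize}

Parts \ref{it:trace} and \ref{it:sifted} of the next proposition are contained in \cite{LMMT24}. We recall the short proofs.

\begin{prop}\label{prop:LMMT}
Suppose that $E$ has heights $\geq 2$.
\begin{enumerate}
\item\label{it:trace} For $\cC\in\Catp$, the maps $K(\cC)\leftarrow K(\cC^\flat)\to\TC(\cC^\flat)$ are $E$-equivalences.
\item\label{it:conn} For any ring $A$, the map $\cU(\tau_{\geq 0}A)\to\cU(A)$ is an $E$-equivalence. In particular, the motives of connective rings generate $\Mot_E$.
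\item\label{it:sifted} For a simplicial ring $A_\bullet$, the map $|K(A_\bullet)|\to K(|A_\bullet|)$ is an $E$-equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\tau_{\geq 0}A\to A$ is a $T(m)$-equivalence for all $m\geq 1$. It remains so after tensoring with any ring $B$. Hence \ref{it:conn} follows from (K1) and (R2). The assertion on the first map in \ref{it:trace} follows from (K1) by reduction to rings.

For a connective ring $R$, the fiber in (K2) is a $K(\Z)$-module, and $K(\Z)$ is $E$-acyclic by (K1). Thus $K(R)\to\TC(R)$ is an $E$-equivalence. By (C3) and reduction to rings, so is the second map in \ref{it:trace}.

For \ref{it:sifted}, the map $|\tau_{\geq 0}A_\bullet|\to|A_\bullet|$ is a $T(m)$-equivalence for all $m\geq 1$. By (K1) we may therefore assume that $A_\bullet$ is connective, and then we may replace $K$ by $\TC$. Now use (C3) and the fact that $\THH$ preserves geometric realizations of rings.
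\end{proof}

\section{Purity for cyclotomic spectra}\label{sec:cyc}

\begin{defi}
We put $\Cyc=\CycSp_{\geq 0}\otimes\Sp$, the tensor product being taken in presentable categories.
\end{defi}

This is a presentably symmetric monoidal stable category. It carries a right complete $t$-structure whose bounded below part is the same as that of $\CycSp$ \cite[Section C.1.2]{Lur18}. In particular, every $X\in\Cyc$ is the colimit of its covers $\tau_{\geq -k}X$. The inclusion $\CycSp_{\geq 0}\to\Cyc$ is symmetric monoidal and preserves colimits. From now on we regard connective cyclotomic spectra as objects of $\Cyc$, and $E$-acyclicity always refers to this category. We write $\TC(X)=\Hom_{\Cyc}(1,X)$ for all $X\in\Cyc$.

The goal of this section is the following result.

\begin{theo}\label{th:cyc_purity}
Suppose that $E$ has heights $\geq 2$. Let $f:R\to R'$ be a map of connective rings such that the spectrum $\prod_{\N}\Fiber(f)$ is $T(m)$-acyclic for all $m\geq 1$. Then $\THH(R)\to\THH(R')$ is an $E$-equivalence in $\Cyc$. The hypothesis holds in each of the following cases:
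\begin{enumerate}
\item\label{it:bounded} the fiber of $f$ is bounded above;
\item\label{it:acyclic} $R'=0$, and $R$ is $T(m)$-acyclic for all $m\geq 1$.
\end{enumerate}
\end{theo}

We first establish the basic properties of $\Cyc$.

\begin{prop}\label{prop:cyc}
\begin{enumerate}
\item\label{it:compact} The functor $\TC/p:\Cyc\to\Sp$ preserves colimits.
\item\label{it:generator} The object $P_1$ generates $\Cyc$.
\item\label{it:detect} Let $Y\in\CycSp_{\geq 0}$. If the spectrum $\TR(Y)$ is $E$-acyclic, then $Y$ is $E$-acyclic in $\Cyc$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\in\Cyc$ be connective. For any $X$, the spectrum $\Hom(Z,\tau_{<-k}X)$ is concentrated in degrees $<-k$. Hence
\begin{equation}\label{eq:covers}
\Hom(Z,X)\cong\varinjlim_k\Hom(Z,\tau_{\geq -k}X).
\end{equation}

\ref{it:compact} By (C3), the restriction of $\TC/p$ to $\CycSp_{\geq 0}$ extends to a colimit-preserving functor $G:\Cyc\to\Sp$. By exactness, $G$ agrees with $\TC/p$ on bounded below objects. Both functors commute with the colimit $X=\varinjlim_k\tau_{\geq -k}X$, by \eqref{eq:covers} applied to $Z=1$. So they agree everywhere.

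\ref{it:generator} Suppose that $\Hom(P_1,X)=0$. Then
\[
\TR(\tau_{\geq -k}X)\cong\Omega\Hom(P_1,\tau_{<-k}X).
\]
By (C2) the left hand side is concentrated in degrees $\geq -k$. The right hand side is concentrated in degrees $<-k$, so both vanish. Since $\TR$ is conservative on bounded below objects, we get $\tau_{\geq -k}X=0$ for all $k$. Thus $X=0$.

\ref{it:detect} The forgetful functor $\TCart\to\Sp$ is conservative and $t$-exact, and it preserves colimits. Hence the $t$-structure on $\TCart$ is right complete, that is, $\TCart\simeq\TCart_{\geq 0}\otimes\Sp$. The left adjoint $(-)/V:\TCart_{\geq 0}\to\CycSp_{\geq 0}$ therefore extends to a colimit-preserving functor
\[
q:\TCart\to\Cyc.
\]
By the full faithfulness in (C2) we have $Y\cong q(\TR(Y))$. The Cartier module $\TR(Y)\otimes E$ has zero underlying spectrum, so it vanishes. It follows that $Y\otimes E\cong q(\TR(Y)\otimes E)=0$.
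\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cyc_purity}]
In case \ref{it:bounded} the product $\prod_\N\Fiber(f)$ is bounded above, and in case \ref{it:acyclic} it is an $R$-module. So the hypothesis holds in both cases.

Apply Proposition \ref{prop:cyc} \ref{it:detect} to the cone of $\THH(f)$. It reduces us to proving that $\TR(R)\to\TR(R')$ is an $E$-equivalence of spectra. We follow the method of \cite{KM24}.

Put $R_i=R[t]/t^i$ and $R'_i=R'[t]/t^i$. The limit in (C4) is the fiber of a natural endomorphism of $\prod_iK(R_i,(t))$, and this product is a natural retract of $\prod_iK(R_i)$. It is therefore enough to show that
\[
\prod_iK(R_i)\to\prod_iK(R_i')
\]
is an $E$-equivalence. Passing to connective covers is an $E$-equivalence, so by (K3) we may instead consider the map on $K$-theory induced by
\[
\Perf\Big(\prod_i\Proj R_i\Big)\to\Perf\Big(\prod_i\Proj R'_i\Big).
\]
Both categories are generated by the sequences of free modules of arbitrary finite ranks $(r_i)_i$. On the endomorphism ring of such a sequence, the functor induces the map
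\[
\prod_iM_{r_i}(R_i)\to\prod_iM_{r_i}(R'_i).
\]
Its fiber is a product of at most countably many copies of $\Fiber(f)$. So it is a $T(m)$-equivalence for all $m\geq 1$. We conclude by (K1) and reduction to rings.
\end{proof}

\section{Localizing motives at heights at least two}\label{sec:main}

In this section $E$ has heights $\geq 2$. Consider the functor
\[
\Phi:\Catp\to\Cyc_E,\qquad\Phi(\cC)=\THH(\cC^\flat).
\]
It is lax symmetric monoidal and commutes with filtered colimits. We prove the following result.

\begin{theo}\label{th:main}
The functor $\Phi$ is a symmetric monoidal finitary localizing invariant, and the induced functor
\[
\Phi:\Mot_E\to\Cyc_E
\]
is an equivalence. For a ring $A$ we have $\Phi(\cU(A))\cong\THH(\tau_{\geq 0}A)$.
\end{theo}

\subsection{Construction of the realization}

\begin{lemma}\label{lem:localizing}
The functor $\Phi$ is a localizing invariant.
\end{lemma}

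\begin{proof}
Clearly $\Phi(0)=0$. Let $0\to\cA\to\cB\to\cC\to 0$ be an exact sequence in $\Catp$, and let $\cQ$ be the cofiber of $\cA^\flat\to\cB^\flat$. By \eqref{eq:cofiber}, it suffices to prove that the functor $\cQ\to\cC^\flat$ induces an $E$-equivalence on $\THH$.

Both categories are generated by the objects $h_x$ with $x\in\cB$, since each object of $\cC$ is a retract of the image of an object of $\cB$. By reduction to rings and Theorem \ref{th:cyc_purity} \ref{it:bounded}, it suffices to prove that the map
\begin{equation}\label{eq:compare}
\Hom_\cQ(h_x,h_y)\to\tau_{\geq 0}\Hom_\cC(x,y)
\end{equation}
has a bounded above fiber for $x,y\in\cB$.

Let $(a_i\to y)_i$ be the filtered system of objects of $\cA$ over $y$. For $a\in\cA$ we have $\varinjlim_i\Hom(a,a_i)\cong\Hom(a,y)$. Since $\tau_{\geq 0}$ commutes with filtered colimits, the map $\varinjlim_ih_{a_i}\to h_y$ is an isomorphism on $\cA$. Thus $h'_y=\varinjlim_ih_{a_i}$ in the notation of \eqref{eq:quotient}. Put
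\[
X=\varinjlim_i\Hom_\cB(x,a_i),\qquad Y=\Hom_\cB(x,y).
\]
Then $\Hom_\cC(x,y)=\Cone(X\to Y)$, and \eqref{eq:compare} is the natural map
\[
\Cone(\tau_{\geq 0}X\to\tau_{\geq 0}Y)\to\tau_{\geq 0}\Cone(X\to Y).
\]
Its source and its target both map to $\Cone(X\to Y)$ with bounded above fiber. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:unit_map}
For a small additive category $\cA$, the unit $\cA\to(\Perf\cA)^{\add}$ induces an isomorphism $\THH(\cA)\xto{\sim}\Phi(\Perf\cA)$ in $\Cyc_E$.
\end{lemma}

\begin{proof}
Put $\cC=\Perf\cA$. The unit is a fully faithful functor of additive categories. Let $\cQ$ be the cofiber of $\Perf\cA\to\cC^\flat$. By \eqref{eq:cofiber} we need to show that $\THH(\cQ)$ is $E$-acyclic.

Let $\cQ_0\subset\cQ$ consist of those objects whose endomorphism ring is $T(m)$-acyclic for all $m\geq 1$. Equivalently, all mapping spectra out of such an object are $T(m)$-acyclic. Hence $\cQ_0$ is a thick subcategory. We claim that it contains $h_z$ for all $z\in\cC$.

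Let $x\to y\to z$ be a cofiber sequence in $\cC$, and let $N\in\cC^\flat$ be the total cofiber of $h_x\to h_y\to h_z$. The values of $N$ are total cofibers of connective covers of cofiber sequences, so they are bounded above. Since $N$ is built from finitely many representable functors, the ring $\End_{\cC^\flat}(N)$ is bounded above. The spectrum $\End_\cQ(N)$ is a module over this ring, so $N$ lies in $\cQ_0$. It follows that if two of the objects $h_x,h_y,h_z$ lie in $\cQ_0$, then so does the third.

Thus the objects $z$ with $h_z\in\cQ_0$ form a thick subcategory of $\cC$. It contains $\cA$, hence it is all of $\cC$. This proves the claim.

The rings $\End_\cQ(h_z)$ are connective by \eqref{eq:quotient}. We conclude by reduction to rings and Theorem \ref{th:cyc_purity} \ref{it:acyclic}.
\end{proof}

\begin{lemma}\label{lem:monoidal}
The lax symmetric monoidal functor $\Phi$ is symmetric monoidal.
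\end{lemma}

\begin{proof}
The isomorphism of Lemma \ref{lem:unit_map} is a monoidal natural transformation whose source is symmetric monoidal in $\cA$. Hence the unit map $1\to\Phi(\Sp^\omega)$ is an isomorphism, and so is the structure map
\[
\mu:\Phi(\cC)\otimes\Phi(\cD)\to\Phi(\cC\otimes\cD)
\]
when $\cC$ and $\cD$ are the categories of perfect modules over connective rings.

By Lemma \ref{lem:localizing}, the source and the target of $\mu$ are finitary localizing invariants in each variable. They take values in an $E$-local category. So in each variable $\mu$ extends to a morphism of colimit-preserving functors on $\Mot_E$. Applying Proposition \ref{prop:LMMT} \ref{it:conn} to one variable at a time, we see that $\mu$ is always an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Lemmas \ref{lem:localizing} and \ref{lem:monoidal} we obtain a colimit-preserving symmetric monoidal functor $\Phi:\Mot_E\to\Cyc_E$. The formula for $\Phi(\cU(A))$ follows from Proposition \ref{prop:LMMT} \ref{it:conn} and Lemma \ref{lem:unit_map}.

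We first show that the map
\begin{equation}\label{eq:on_unit}
\Phi:\Hom_{\Mot_E}(1,M)\to\Hom_{\Cyc_E}(1,\Phi(M))
\end{equation}
is an isomorphism for all $M$. By Lemma \ref{lem:unit} and Proposition \ref{prop:cyc} \ref{it:compact}, both sides are colimit-preserving functors $\Mot_E\to\Sp_E$. The corresponding localizing invariants are $L_EK(\cC)$ and $L_E\TC(\cC^\flat)$. These are naturally isomorphic by Proposition \ref{prop:LMMT} \ref{it:trace}. So there exists some natural isomorphism $\beta$ between the two sides of \eqref{eq:on_unit}.

By the Yoneda lemma, $\beta(f)=\Phi(f)\circ a$ for an element $a$ of the commutative ring $\pi_0\End_{\Cyc_E}(1)$. Taking $M=1$, we find $f$ with $\Phi(f)\circ a=1$. Hence $a$ is invertible, and \eqref{eq:on_unit} is an isomorphism.

Next, let $N=\varinjlim_iN_i$ be the colimit of a sequence of trace-class morphisms in $\Mot$. By Lemma \ref{lem:trace_class}, the map
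\[
\Hom_{\Mot_E}(N,M)\to\Hom_{\Cyc_E}(\Phi(N),\Phi(M))
\]
is the limit of the maps \eqref{eq:on_unit} for the objects $N_i^\vee\otimes M$. So it is an isomorphism. Such objects $N$ generate by (R1), hence $\Phi$ is fully faithful.

The essential image of $\Phi$ is therefore closed under colimits, shifts and retracts. It contains $\THH(\bS[t])$, hence its retract $P_1$. By Proposition \ref{prop:cyc} \ref{it:generator} it is all of $\Cyc_E$. \qed

\subsection{Classification of localizing invariants}

\begin{cor}\label{cor:invariants}
Suppose that $E$ has heights $\geq 2$.
\begin{enumerate}
\item\label{it:univ} Let $\cT$ be an $E$-local presentable stable category. The assignment
\[
G\mapsto\big(\cC\mapsto G(\THH(\cC^\flat))\big)
\]
is an equivalence from the category of colimit-preserving functors $\CycSp_{\geq 0}\to\cT$ to the category of finitary localizing invariants $\Catp\to\cT$.
\item\label{it:line} The reduced motive $\wt\cU(\bS[t])=\Cone(\cU(\bS)\to\cU(\bS[t]))$ generates $\Mot_E$. Hence a morphism of finitary localizing invariants with values in $\cT$ is an isomorphism if it is an isomorphism on $\bS[t]$.
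\item\label{it:dual} The assignment $X\mapsto L_E\TC(X\otimes-)$ is an equivalence from $\Cyc_E$ to the category of colimit-preserving functors $\Cyc_E\to\Sp_E$. In particular, every finitary localizing invariant with values in $\Sp_E$ has the form $L_E\TC(X\otimes\THH((-)^\flat))$ for a unique $X\in\Cyc_E$.
\end{enumerate}
\end{cor}

\begin{proof}
Write $\Fun^L$ for colimit-preserving functors. Part \ref{it:univ} follows from the equivalences
\[
\Fun^L(\CycSp_{\geq 0},\cT)\simeq\Fun^L(\Cyc_E,\cT)\simeq\Fun^L(\Mot_E,\cT)\simeq\Fun^L(\Mot,\cT).
\]
Part \ref{it:line} holds because $\Phi(\wt\cU(\bS[t]))=P$ has the generator $P_1$ as a retract.

For \ref{it:dual}, let $\cA\subset\Sp$ be the category of $E$-acyclic spectra. Since $\Mot$ is dualizable, we have a short exact sequence
\[
0\to\Fun^L(\Mot,\cA)\to\Fun^L(\Mot,\Sp)\to\Fun^L(\Mot,\Sp_E)\to 0.
\]
By (R2) the middle term is $\Mot$, and the left term consists of the $E$-acyclic motives. Hence $M\mapsto L_EK(M\otimes-)$ is an equivalence from $\Mot_E$ to $\Fun^L(\Mot_E,\Sp_E)$. It remains to apply Theorem \ref{th:main}.
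\end{proof}

\section{Motives over a base and the K\"unneth formula}\label{sec:base}

In this section we prove Theorem \ref{th:base_intro}.

\subsection{Motives over a commutative ring spectrum}

\begin{theo}\label{th:base}
Suppose that $E$ has heights $\geq 2$, and let $R$ be an $\bE_\infty$-ring. There are symmetric monoidal equivalences
\[
(\Mot_R)_E\simeq\Mod_{\cU(R)}(\Mot_E)\simeq\Mod_{\THH(\tau_{\geq 0}R)}(\Cyc_E).
\]
\end{theo}

\begin{proof}
The second equivalence follows from Theorem \ref{th:main} and Proposition \ref{prop:LMMT} \ref{it:conn}.

Let $f^*:\Mot\to\Mot_R$ be the extension of scalars. Its right adjoint $f_*$ is the restriction of scalars \cite{E25}. It preserves colimits, and $f_*f^*M\cong\cU(R)\otimes M$. This adjunction descends to the $E$-localizations, where it gives a symmetric monoidal functor
\[
\Mod_{\cU(R)}(\Mot_E)\to(\Mot_R)_E.
\]
The right adjoint of this functor preserves colimits, and the unit is an isomorphism on free modules. So the functor is fully faithful. It remains to show that the image of $f^*$ generates $(\Mot_R)_E$.

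Let $A$ be an $R$-algebra, and let $A_\bullet=R^{\otimes(\bullet+1)}\otimes A$ be its bar resolution by $R$-algebras. Each $\cU(A_k)$ lies in the image of $f^*$. For any $R$-algebra $B$, the map
\[
|K(A_\bullet\otimes_RB)|\to K(A\otimes_RB)
\]
is an $E$-equivalence by Proposition \ref{prop:LMMT} \ref{it:sifted}. By (R2), the map $|\cU(A_\bullet)|\to\cU(A)$ is an $E$-equivalence in $\Mot_R$. Since the objects $\cU(A)$ generate $\Mot_R$, we are done.
\end{proof}

\begin{cor}
Suppose that $E$ has heights $\geq 2$. For maps of $\bE_\infty$-rings $R_1\leftarrow R_0\to R_2$, the functor
\[
\Mot_{R_1}\otimes_{\Mot_{R_0}}\Mot_{R_2}\to\Mot_{R_1\otimes_{R_0}R_2}
\]
becomes an equivalence after $E$-localization.
\end{cor}

\begin{proof}
This functor is fully faithful by \cite{E25}. It is a symmetric monoidal functor between rigid categories, so its right adjoint preserves colimits. Hence it remains fully faithful after $E$-localization. Its image contains the image of $\Mot$, which generates the localized target by Theorem \ref{th:base}.
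\end{proof}

\subsection{A counterexample to the K\"unneth formula}

For an abelian group $G$, let $\cE_G$ be the rigid symmetric monoidal category of $G$-graded spectra. As explained in \cite{E25}, the category $\Mot_{\cE_G}$ is the target of the universal finitary localizing invariant of stable categories with a $G$-action. We have $\cE_{G_1}\otimes\cE_{G_2}\simeq\cE_{G_1\times G_2}$.

\begin{prop}
Let $G_1=G_2=\Z/2$ and $G=G_1\times G_2$. The functor
\[
\Mot_{\cE_{G_1}}\otimes_{\Mot}\Mot_{\cE_{G_2}}\to\Mot_{\cE_G}
\]
is not essentially surjective. For odd $p$, this remains true after $T(n)$-localization for any $n\geq 1$.
\end{prop}

\begin{proof}
The image is generated by the motives of the categories $\cC_1\otimes\cC_2$, where $G_i$ acts on $\cC_i$. We construct a finitary localizing invariant which vanishes on all of them, but does not vanish identically.

For an autoequivalence $g$ of $\cC\in\Catp$, let $\THH(\cC,g)$ be $\THH$ with coefficients in the associated bimodule. As a functor of the pair $(\cC,g)$, it is symmetric monoidal, finitary and localizing \cite{HSS17}. The endomorphism of $\THH(\cC,g)$ induced by $g$ itself is homotopic to the identity. Indeed, the twisted cyclic bar construction is a paracyclic object, so its realization carries an action of $\mathbb R$, in which $1\in\mathbb R$ acts by $g$.

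Let $g_i\in G_i$ be the generators, and put $g=(g_1,g_2)$ and $h=(g_1,1)$. Since $G$ is abelian, $h$ acts naturally on $\THH(\cC,g)$ for any $G$-category $\cC$. Define
\[
F(\cC)=\Cone\big(1+h:\THH(\cC,g)\to\THH(\cC,g)\big)[1/2].
\]
For $\cC=\cC_1\otimes\cC_2$ we have
\[
\THH(\cC,g)\cong\THH(\cC_1,g_1)\otimes\THH(\cC_2,g_2).
\]
Here $h$ acts by $g_1\otimes\mathrm{id}$, which is homotopic to the identity. So $F(\cC_1\otimes\cC_2)=0$.

Now let $\cC=\Sp^\omega\times\Sp^\omega$, where $G$ permutes the factors through the sum map $G\to\Z/2$. Then $g$ acts trivially, $\THH(\cC,g)=\bS\oplus\bS$, and $h$ interchanges the summands. We get $F(\cC)\cong\bS[1/2]\oplus\Sigma\bS[1/2]$. This spectrum is nonzero, and for odd $p$ it is not $T(n)$-acyclic.
\end{proof}

\section{Localizing motives at height one}\label{sec:one}

In this section $p$ is odd and $E=T(1)$, so that $\Sp_E$ is the category of $K(1)$-local spectra. Put $\cD=\Fun(BS^1,\Sp_E)$. Colimits in $\cD$ and homotopy orbits of its objects are understood $E$-locally. Topological Hochschild homology defines a colimit-preserving symmetric monoidal functor
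\[
\Theta=L_E\THH:\Mot_E\to\cD.
\]

Let $e\in\Mot$ be the motive of the category of finite $p$-power torsion spectra, so that $e=\cU(\End(\bS/p))$. We have a cofiber sequence $e\to 1\to\cU(\bS[1/p])$ whose last term is an idempotent algebra. Thus $e\otimes\Mot$ is a smashing ideal. It is generated by the motives of $p$-power torsion categories, and it is the kernel of the quotient functor $\Mot\to\Mot_{\bS[1/p]}$. The same holds after $E$-localization. Note that $\Theta(e)\cong 1$. The following is Theorem \ref{th:one_intro}.

\begin{theo}\label{th:one}
The functor $\Theta$ restricts to an equivalence $e\otimes\Mot_E\xto{\sim}\cD$.
\end{theo}

For connective rings, the isomorphism in the next proposition is due to Devalapurkar and Raksit \cite[Theorem 0.4.2]{DR25}. We also need its compatibility with $\Theta$, so we derive it from their main theorem.

\begin{prop}\label{prop:norm}
For $M\in e\otimes\Mot_E$, the map
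\[
\Theta:\Hom_{\Mot_E}(1,M)\to\Hom_\cD(1,\Theta M)=(\Theta M)^{hS^1}
\]
is naturally the composition of an isomorphism $\Hom_{\Mot_E}(1,M)\cong\Sigma(\Theta M)_{hS^1}$ with the norm map.
\end{prop}

\begin{proof}
For $Y\in\CycSp_{\geq 0}$, let $\sh(Y)=\tau_{\geq 0}(Y^{tC_p})$ be the shift of $Y$ \cite[Section IV.4]{NS18}. Let $d:\sh(Y)\to Y^{tC_p}$ be the natural map, and let $c:Y\to\sh(Y)$ be the lift of the Frobenius of $Y$ along $d$. The Frobenius of $\sh(Y)$ is by definition $c^{tC_p}\circ d$. Thus $d$ is a diagonal filler for the square which makes $c$ a map of cyclotomic spectra. Hence the Frobenius of $\Fiber(c)$ is equivariantly null.

Let $j$ be the connective cover of the $K(1)$-local sphere. By \cite[Theorem 0.1.4]{DR25}, there is an isomorphism of cyclotomic $\bE_\infty$-rings
\[
\THH(\Z)^\wedge_p\cong\sh(j^{\triv}).
\]
Put $I=\Fiber(\bS^{\triv}\to\THH(\Z))$ and $J=\Fiber(j^{\triv}\to\sh(j^{\triv}))$. We obtain a map $I\to J$ over $\bS^{\triv}\to j^{\triv}$. Modulo $p$, its cone is $\Cone(\bS\to j)^{\triv}$.

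Let $\cA$ be a small additive category, and put $X=\THH(\cA)$. We write $K(\cA\otimes B)$ for $K(\Perf\cA\otimes\Perf B)$. Consider the natural maps
\begin{align*}
K(e\otimes\cU(\Perf\cA))&=\Fiber\big(K(\cA\otimes\bS)\to K(\cA\otimes\bS[1/p])\big)\\
&\to\Fiber\big(K(\cA\otimes\bS)\to K(\cA\otimes\Z[1/p])\big)\\
&\leftarrow\Fiber\big(K(\cA\otimes\bS)\to K(\cA\otimes\Z)\big)\\
&\to\TC(X\otimes I)\to\TC(X\otimes J).
\end{align*}
We claim that all four arrows are $E$-equivalences. By (C3) and reduction to rings, we may assume that $\cA=\Proj R$ for a connective ring $R$.
\begin{itemize}
\item For the first arrow, use (K2) and the vanishing of $\TC/p$ on connective rings in which $p$ is invertible.
\item For the second, use (K1): the map $R\otimes\Z\to R\otimes\Z[1/p]$ is a $T(0)\oplus T(1)$-equivalence.
\item For the third, use (K2).
\item For the fourth, use (C3) and the fact that $\bS\to j$ is an $E$-equivalence.
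\end{itemize}

The chosen nullhomotopy of the Frobenius of $J$ gives one for $X\otimes J$, naturally in $X$. Since $X\otimes J$ is bounded below, it follows from \cite[Lemma II.4.2]{NS18} that after $p$-completion the map $\TC(X\otimes J)\to(X\otimes J)^{hS^1}$ is the norm map from $\Sigma(X\otimes J)_{hS^1}$. The maps $X\otimes J\to X\otimes j\leftarrow X$ are $E$-equivalences of underlying spectra, because $\THH(\Z)$ is a $\Z$-module. Altogether, for $\cC=\Perf\cA$ we obtain a natural factorization
\begin{equation}\label{eq:norm}
L_EK(e\otimes\cU(\cC))\xto{\sim}\Sigma(\Theta\cC)_{hS^1}\to(\Theta\cC)^{hS^1}
\end{equation}
of the map induced by the cyclotomic trace.

Now let $\cC\in\Catp$ be arbitrary. The counit $\cC^\flat\to\cC$ induces an isomorphism on $\Theta$, by reduction to rings. It also induces an isomorphism on $L_EK(e\otimes-)$. This follows from (K1), since for any ring $A$ the map
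\[
\End(\bS/p)\otimes\tau_{\geq 0}A\to\End(\bS/p)\otimes A
\]
is a $T(0)\oplus T(1)$-equivalence. Taking $\cA=\cC^{\add}$, we obtain \eqref{eq:norm} naturally in $\cC\in\Catp$.

The functor $\cU$ is a Dwyer--Kan localization \cite{RSW25}, so this factorization descends to $\Mot$, and hence to $\Mot_E$. Finally, the trace $L_EK(M)\to(\Theta M)^{hS^1}$ is the map induced by $\Theta$. This follows from the Yoneda lemma, as both maps take $1$ to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:one}]
The category $e\otimes\Mot$ is a retract of $\Mot$, so it is dualizable. Hence it is generated by the colimits $N=\varinjlim_iN_i$ of sequences of compact morphisms in $e\otimes\Mot$ \cite{E24}. The inclusion into $\Mot$ has a colimit-preserving right adjoint, so these morphisms are compact in $\Mot$. By (R1) they have witnesses $w_i:1\to N_i^\vee\otimes N_{i+1}$.

For $Y\in\cD$ put
\[
t(Y)=\Cone(\Sigma Y_{hS^1}\to Y^{hS^1})=L_E(Y^{tS^1}).
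\]
The functor $t$ and the transformation $Y^{hS^1}\to t(Y)$ are lax symmetric monoidal \cite[Section I.4]{NS18}. Let $M\in e\otimes\Mot_E$. By Lemma \ref{lem:trace_class} and Proposition \ref{prop:norm}, the cone of the map
\[
\Hom_{\Mot_E}(N,M)\to\Hom_\cD(\Theta N,\Theta M)
\]
is $\varprojlim_it(\Theta(N_i^\vee\otimes M))$.

The transition map $N_{i+1}^\vee\otimes M\to N_i^\vee\otimes M$ is the composition
\[
N_{i+1}^\vee\otimes M\xto{w_i\otimes\mathrm{id}}N_i^\vee\otimes N_{i+1}\otimes N_{i+1}^\vee\otimes M\to N_i^\vee\otimes M.
\]
After applying $t\circ\Theta$, it therefore factors through multiplication by the image of $w_i$ in $\pi_0t(\Theta(N_i^\vee\otimes N_{i+1}))$. The object $N_i^\vee\otimes N_{i+1}$ lies in the ideal $e\otimes\Mot$, so this image is zero by Proposition \ref{prop:norm}. Thus all transition maps in the tower vanish, and its limit is zero. This proves that $\Theta$ is fully faithful on $e\otimes\Mot_E$.

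The category $\cD$ is generated by $L_E\Sigma^\infty_+S^1$, which is a retract of $\Theta(e\otimes\cU(\bS[t]))$. Hence $\Theta$ is essentially surjective.
\end{proof}

\end{document}
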